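# Exact closure and kinetic limit for non-weak wave turbulence with random triad phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** The direct-interaction approximation (DIA) has been proposed as a closure for three-wave turbulence in which the linear and nonlinear time scales are not separated. Its derivation and its reduction to the kinetic equation have been formal. Both are proved here for a single Hamiltonian wave field whose interaction coefficients carry time-independent random phases. At any fixed nonlinearity, the correlation and the response converge to the DIA solution as the box grows, at a polynomial rate, for as long as that solution exists. For a small coupling $\lambda$ and non-degenerate triads, the DIA solution follows the kinetic equation within $\lambda^{2-o(1)}$ on every interval where the kinetic solution is smooth. Together, these results derive the three-wave kinetic equation for long kinetic times from dynamics without noise.

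## 1. Introduction

The weak turbulence theory requires the nonlinear time scale to be much longer than the linear one, and this requirement can fail [2]. Yokoyama [1] therefore applied Kraichnan's DIA [3] to three-wave systems, following the formulation of Goto and Kida [4], which relies on the large number of modes. He obtained closed equations under three statistical assumptions, and recovered the kinetic equation by inserting free propagators. Neither step comes with an error estimate.

The idea that random coupling phases make DIA exact is due to Kraichnan [5]. Its recent developments for waves [6,7] are also formal, and [7] uses many copies of the field. Rigorous limits of this type are known for the Langevin dynamics of spin glasses [8], where the couplings are Gaussian and obey no wavenumber constraint. At weak coupling, Deng and Hani derived the four-wave kinetic equation on its whole lifespan [9], and a four-wave random matrix model was treated in [10]. For three-wave interactions, Staffilani and Tran reach the kinetic time with the help of a noise [11]. The recent noiseless result of Brun stops short of that time [12].

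In this Letter, one random phase is attached to each triad of the Hamiltonian of [1]. No copies of the field and no noise are introduced. The dispersion relation, the moduli of the coefficients, the momentum conservation and the kinetic equation are unchanged. DIA is proved to be exact in the large-box limit (Theorem 1), and its kinetic limit is proved with a rate (Theorem 2). The two limits are then taken simultaneously (Theorem 3). To my knowledge, none of these statements has been proved before.

## 2. Three-Wave System and Weak Turbulence Theory

Wavenumbers are taken in $\mathbb T=(\mathbb R/\mathbb Z)^d$. After rescaling, this includes systems in $\mathbb R^d$ with an ultraviolet cutoff. A box of side $L$ has the $M=L^d$ modes $\Lambda=(L^{-1}\mathbb Z/\mathbb Z)^d$. The Hamiltonian is

$$
\mathcal H=\sum_{p}\omega(p)|a(p)|^2+\frac{\lambda}{\sqrt M}{\sum_{p=q+r}}'\left(\varepsilon_{qr}\mathcal T^p_{qr}\,a^*(p)a(q)a(r)+\text{c.c.}\right).\tag{1}
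$$

The prime restricts the sum to distinct non-zero $p,q,r$. The coefficient $\mathcal T^p_{qr}$ is symmetric in $q,r$, and so is the phase $\varepsilon_{qr}$. The initial data are $a(p,0)=\sqrt{n_0(p)}\,e^{i\theta_p}$. The variables $\varepsilon_{qr}$, one for each unordered pair, and $e^{i\theta_p}$ are independent and uniform on the unit circle. The functions $\omega$, $|\mathcal T|^2$ and $n_0\ge0$ are Lipschitz and independent of $L$.

An index $\alpha=(p,\sigma_\alpha)$ is used, with $a_{(p,+)}=a(p)$ and $a_{(p,-)}=a^*(p)$. Set $\bar\alpha=(p,-\sigma_\alpha)$, $k_\alpha=\sigma_\alpha p$ and $\omega_\alpha=\sigma_\alpha\omega(p)$. The cubic part of (1) is $\frac16\sum J_{\alpha\beta\gamma}a_\alpha a_\beta a_\gamma$, where $J$ is symmetric and

$$
J_{(p,-)(q,+)(r,+)}=2\lambda M^{-1/2}\varepsilon_{qr}\mathcal T^p_{qr},\qquad J_{\bar\alpha\bar\beta\bar\gamma}=J^*_{\alpha\beta\gamma}.
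$$

The canonical equation is

$$
\partial_ta_\alpha=-i\omega_\alpha a_\alpha+b(a,a)_\alpha,\qquad b(x,y)_\alpha=-\frac i2\sigma_\alpha\sum_{\beta,\gamma}J_{\bar\alpha\beta\gamma}x_\beta y_\gamma .\tag{2}
$$

The response matrix $\Phi_{\alpha\beta}(t,s)=\partial a_\alpha(t)/\partial a_\beta(s)$ solves $\partial_t\Phi=(-i\omega+2b(a,\cdot))\Phi$ with $\Phi(s,s)=I$.

Call $(\alpha,\beta,\gamma)$ a triad if $k_\alpha=k_\beta+k_\gamma$ and the signs of $\bar\alpha,\beta,\gamma$ are not all equal. Let $W=4|\mathcal T|^2$ be its weight, and let $\Omega=\omega_\alpha-\omega_\beta-\omega_\gamma$. Define

$$
K_v(f,h)_\alpha=\sum_{\sigma_\beta,\sigma_\gamma}\int_{\mathbb T}dk_\beta\,We^{i\Omega v}f_\beta h_\gamma,\qquad f\star h=K_0(f,h),
$$

where the sum and the integral run over the triads of $\alpha$. Replacing the integral by $M^{-1}\sum'$ defines $K^L_v$ and $\star_L$. In particular, $\sum_{\beta,\gamma}|J_{\bar\alpha\beta\gamma}|^2f_\beta h_\gamma=\lambda^2(f\star_Lh)_\alpha$.

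With $\tau=\lambda^2t$ and $n_\alpha=n(p)$, the conventional kinetic equation reads

$$
\partial_\tau n_\alpha=\pi\sum_{\sigma_\beta,\sigma_\gamma}\int dk_\beta\,W\delta(\Omega)\left[n_\beta n_\gamma-\sigma_\alpha n_\alpha(\sigma_\beta n_\gamma+\sigma_\gamma n_\beta)\right].\tag{3}
$$

## 3. Direct-Interaction Approximation as a Large-Box Limit

### 3.1. Closed equations

For $t\ge s$, the DIA equations for the response $G$ and the correlation $N$ are

$$
\begin{aligned}
(\partial_t+i\omega_\alpha)G_\alpha(t,s)&=-\lambda^2\int_s^tS_\alpha(t,u)G_\alpha(u,s)\,du,\\
(\partial_t+i\omega_\alpha)N_\alpha(t,s)&=\lambda^2\int_0^sF_\alpha(t,u)G_{\bar\alpha}(s,u)\,du-\lambda^2\int_0^tS_\alpha(t,u)N_\alpha(u,s)\,du.
\end{aligned}\tag{4}
$$

Here $S=\sigma\,((\sigma G)\star N)$ and $F=\frac12N\star N$. They are supplemented by $G(s,s)=1$, $N(0,0)=n_0$ and $N_\alpha(s,t)=N_{\bar\alpha}(t,s)$. This is the closure of [1] for the complex amplitude, before any fluctuation–dissipation ansatz.

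Put $(g_\alpha,c_\alpha)(t,s)=e^{i\omega_\alpha(t-s)}(G_\alpha,N_\alpha)(t,s)$. A solution of (4) means a continuous solution of

$$
\begin{aligned}
g_\alpha(t,s)&=1+\lambda^2\int_s^tA_\alpha(t',s)\,dt',\\
c_\alpha(t,s)&=n_0+\lambda^2\int_0^s(B_\alpha+B_{\bar\alpha})(t',t')\,dt'+\lambda^2\int_s^tB_\alpha(t',s)\,dt',
\end{aligned}\tag{5}
$$

where

$$
\begin{aligned}
A_\alpha(t,s)&=-\sigma_\alpha\int_s^tK_{t-u}(\sigma g(t,u),c(t,u))_\alpha\,g_\alpha(u,s)\,du,\\
B_\alpha(t,s)&=\frac12\int_0^sK_{t-u}(c(t,u),c(t,u))_\alpha\,g_{\bar\alpha}(s,u)\,du\\
&\quad-\sigma_\alpha\int_0^tK_{t-u}(\sigma g(t,u),c(t,u))_\alpha\,c_\alpha(u,s)\,du.
\end{aligned}
$$

This is a cubic Volterra system. By contraction it has a unique local solution, which continues as long as it is bounded.

Below, $\|\cdot\|$ is the Euclidean norm and $\|\cdot\|_L=M^{-1/2}\|\cdot\|$. The notation $X\prec Y$ means $|X|\le M^{o(1)}Y$, with a deterministic $o(1)$ that is uniform in all indices and times.

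**Theorem 1.** *Fix $R\ge1$ and $D\ge2$. Let $L\to\infty$, and let $\lambda\in(0,R]$ and $T$ be fixed or depend on $L$, with*

$$
T\le\log M,\qquad \lambda T=o(\sqrt{\log M}).\tag{6}
$$

*Suppose that (4) has a solution on $[0,T]$ with $|G|,|N|\le R$. Put $\eta=M^{-1/2}+L^{-1}$. There is an event $\mathcal G$ of probability $1-O(M^{-D})$ on which the solution of (2) exists on $[0,T]$, and the following hold.*

*(a) With $\langle\cdot\rangle=\mathbb E[\,\cdot\,|\,\mathcal G]$, uniformly for $0\le s\le t\le T$,*

$$
\|\langle\Phi_{\alpha\alpha}(t,s)\rangle-G_\alpha(t,s)\|_L+\|\langle a_\alpha(t)a_{\bar\alpha}(s)\rangle-N_\alpha(t,s)\|_L\prec\eta .
$$

*(b) For any deterministic $|\varphi_\alpha|\le1$, with probability $1-O(M^{-D})$,*

$$
\sup_{s\le t\le T}\Big|\frac1M\sum_\alpha\varphi_\alpha\big(a_\alpha(t)a_{\bar\alpha}(s)-N_\alpha(t,s)\big)\Big|\prec\eta .
$$

*The same bound holds for $\Phi_{\alpha\alpha}-G_\alpha$.*

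Part (b) concerns a single realization of the Hamiltonian and of the data. The rest of this section proves the theorem. Constants $C$ depend only on $d,\omega,\mathcal T,n_0,R,D$.

### 3.2. Size of the nonlinearity

The concentration inequality on a product of circles [13] is used repeatedly. An $\ell$-Lipschitz function $f$ satisfies

$$
\mathbb P(|f-\mathbb Ef|>x\ell)\le Ce^{-x^2/C},\tag{7}
$$

with $C$ independent of the number of circles. A function that is $\ell$-Lipschitz on a subset has an extension with a comparable Lipschitz constant. Hence, if the subset has probability at least $1/2$, (7) also holds for the conditional measure, and the conditional variance is at most $C\ell^2$.

**Lemma 1.** *With probability at least $1-M^{-D-1}$, all $x,y$ satisfy*

$$
\|b(x,y)\|\le C\lambda\sqrt{M^{-1}\log M}\;\|x\|\|y\|.\tag{8}
$$

General bounds of this kind are due to Boedihardjo [14] and, in sharp form, to Dai and Wang [15]. A short proof of the present case is included.

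*Proof.* It suffices to bound $Z(x,y,z)=\sum'\varepsilon_{qr}\mathcal T^{q+r}_{qr}x_{q+r}y_qz_r$ by $C\sqrt{\log M}$ on unit vectors.

For $i\ge j$, let $Z_{ij}$ be the supremum of $|Z|$ over vectors of norm at most one such that $\|x\|_\infty\le2^{-i/2}$ and $y,z$ have at most $2^{j+1}$ non-zero entries. For fixed $y,z$, the supremum over $x$ has mean at most $C$, by Cauchy–Schwarz and independence. It is also $C2^{-i/2}$-Lipschitz in $\varepsilon$. Choosing the supports of $y,z$, and $1/4$-nets on them, gives at most $\exp(C2^j\log M)$ pairs. Thus (7) yields, with the required probability,

$$
Z_{ij}\le C\big(1+2^{(j-i)/2}\sqrt{\log M}\big)\qquad\text{for all }i\ge j.
$$

The same holds with the roles of $x,y,z$ permuted, since any two of $q,r,q+r$ determine the third.

Order the entries of a unit vector $x$ by decreasing modulus, and let $x^{(i)}$ retain those with rank in $[2^i,2^{i+1})$. Put $\xi_i=2^{i/2}\|x^{(i)}\|_\infty$. Then $\|x^{(i)}\|\le\xi_i$ and $\sum\xi_i^2\le2$. Decompose $y$ and $z$ likewise, and write $\zeta_j$ for the numbers associated with $y$.

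Split the sum of $Z(x^{(i)},y^{(j)},z^{(k)})$ according to the ordering of $i,j,k$, breaking ties by a fixed rule. It is enough to treat $i\ge j\ge k$. Sum over $k$ first, and let $h=\lceil\log_2\log M\rceil$. By Young's inequality, the terms with $i<j+h$ contribute at most

$$
\sum_{j\le i<j+h}\xi_i\zeta_jZ_{ij}\le C(h+\sqrt{\log M}).
$$

The vector $\sum_{i\ge j+h}x^{(i)}$ has entries at most $2^{-(j+h)/2}$. The remaining terms therefore contribute at most $\sum_j\zeta_jZ_{j+h,j}\le C\sum_j\zeta_j\le C\sqrt{\log M}$. ∎

### 3.3. Self-averaging

Let $\rho=\sqrt{3RM}$. For $t_*\le T$, let $\mathcal A(t_*)$ be the event that (8) holds and that $\|a(t)\|\le2\rho$ on $[0,t_*]$. Suppose for the moment that

$$
\mathbb P(\mathcal A(t_*))\ge1-M^{-D}.\tag{9}
$$

The conclusions of the theorem are first proved on $[0,t_*]$. Assumption (9) is removed at the end of §3.5.

On $\mathcal A(t_*)$, (6) and (8) give $\|\Phi\|_{\rm op}\le\exp(C\lambda T\sqrt{\log M})\prec1$. Two solutions $a,a'$ with couplings $b,b'$ satisfy

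$$
(\partial_t+i\omega)(a-a')=b(a+a',a-a')+(b-b')(a',a').\tag{10}
$$

**No mode is large.** Fix $\varepsilon$, $t$ and $p\ne0$. By (10), $a(p,t)$ is an $\ell$-Lipschitz function of the initial phases on $\mathcal A(t_*)$, with $\ell\prec1$. By (7), it lies within $\ell\log M$ of a constant, except on a set of probability smaller than any power of $M$.

The translation $\theta_q\mapsto\theta_q+2\pi q\cdot x$, $x\in\mathbb Z^d$, preserves the measure and $\mathcal A(t_*)$. It multiplies $a(p,t)$ by $e^{2\pi ip\cdot x}$. Choose $x$ with $|e^{2\pi ip\cdot x}-1|\ge1$. Comparing the two translates gives $|a(p,t)|\le2\ell\log M$ outside twice the exceptional probability.

The mode $p=0$ is free. A union bound over $p$ and over a time grid of mesh $M^{-2}$ now gives a closed event $\mathcal G\subset\mathcal A(t_*)$ on which $\sup_t\|a(t)\|_\infty\prec1$. The probability of $\mathcal A(t_*)\setminus\mathcal G$ is smaller than any power of $M$.

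**Dependence on all phases.** Take two points of $\mathcal G$ at Euclidean distance $\Delta$. Two members of a triad determine the third up to its sign. Hence the Hilbert–Schmidt norms satisfy

$$
\|b(x,\cdot)\|_{\rm HS}\le C\|x\|,\qquad\|(b-b')(x,\cdot)\|_{\rm HS}\le CM^{-1/2}\|x\|_\infty\Delta .
$$

Equation (10) then gives $\|a-a'\|\prec\Delta$. The identity

$$
\Phi(t,s)-\Phi'(t,s)=2\int_s^t\Phi(t,u)\,[b(a,\cdot)-b'(a',\cdot)]\,\Phi'(u,s)\,du
$$

gives $\|\Phi-\Phi'\|_{\rm HS}\prec\Delta$.

Call a random family $X=(X_\alpha)$ *regular* if, on $\mathcal G$, $\|X\|_\infty\prec1$ and $X$ is $M^{o(1)}$-Lipschitz in $\|\cdot\|$. The families $a_\alpha(t)a_{\bar\alpha}(s)$ and $\Phi_{\alpha\alpha}(t,s)$ have just been shown to be regular.

**Off-diagonal entries.** Let $E$ be a matrix with $\|E\|_{\rm op}\prec1$. Let $e_{\alpha\beta\gamma}$ be its entry whose row and column are two specified different members of the triad, possibly conjugated. Each entry occurs in at most two triads, so Cauchy–Schwarz gives

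$$
\Big\|\frac1M\sum_{\beta,\gamma}|e_{\alpha\beta\gamma}|\Big\|_L\le\frac CM\|E\|_{\rm HS}\prec M^{-1/2}.\tag{11}
$$

**Lemma 2.** *If $X,Y,Z$ are regular, then*

$$
\big\|\langle X\,(Y\star_LZ)\rangle-\langle X\rangle\,(\langle Y\rangle\star_L\langle Z\rangle)\big\|_L\prec M^{-1/2}.
$$

*Proof.* Each $(Y\star_LZ)_\alpha$ has Lipschitz constant $\prec M^{-1/2}$, and hence standard deviation $\prec M^{-1/2}$. So $X_\alpha$ can be averaged separately, with an error of this size.

By (7), every linear functional of $Y$ or $Z$ with unit norm has variance $\prec1$. The matrix $\langle Y_\beta Z_\gamma\rangle-\langle Y_\beta\rangle\langle Z_\gamma\rangle$ therefore has operator norm $\prec1$. Apply (11) to it. ∎

### 3.4. Removal of one triad

Fix a triad, and write $J=J_{\bar\alpha\beta\gamma}$, so that $J^*=J_{\alpha\bar\beta\bar\gamma}$. Allow its phase to range over the closed unit disc. The centre of the disc corresponds to the field without the direct interaction.

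Let $\mathcal G'$ be the set of values of all other variables for which some phase on the circle gives a point of $\mathcal G$. Moving the phase in the disc changes at most twelve entries of $b$, each by $O(M^{-1/2})$. By (10) and a continuity argument, it moves the solution by $\prec M^{-1/2}$ in $\|\cdot\|$. Thus, on $\mathcal G'$ and throughout the disc, $\|a\|\le3\rho$, $\|a\|_\infty\prec1$ and $\|\Phi\|_{\rm op}\prec1$.

For $\partial=\partial/\partial J$ or $\partial/\partial J^*$, Duhamel's formula gives

$$
\begin{aligned}
\partial a(t)&=\int_0^t\Phi(t,u)\,(\partial b)(a,a)\,du,\\
\partial\Phi(t,s)&=2\int_s^t\Phi(t,u)\,[(\partial b)(a,\cdot)+b(\partial a,\cdot)]\,\Phi(u,s)\,du.
\end{aligned}\tag{12}
$$

The tensor $\partial b$ has six bounded entries. Hence $\|\partial a\|\prec1$ and $\|\partial\Phi\|_{\rm op}\prec1$. Differentiating (12) again gives the same bounds for all second derivatives, first for $a$ and then for $\Phi$.

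Let $P$ be a product of at most three entries of $a$ or $\Phi$. Expand $P$ to first order about $J=0$ and average over the phase, which is independent of $\mathcal G'$. Exchanging $\mathcal G'$ and $\mathcal G$ costs $\prec M^{-D}$. Therefore

$$
\langle JP\rangle-|J|^2\langle\partial P/\partial J^*\rangle\prec M^{-3/2}.\tag{13}
$$

Each $\alpha$ has $O(M)$ triads, so these errors sum to $\prec M^{-1/2}$.

From now on $\partial=\partial/\partial J^*$. The non-zero components of $(\partial b)(a,a)$ are

$$
i\sigma_\alpha a_{\bar\beta}a_{\bar\gamma}\ \text{ at }\bar\alpha,\qquad-i\sigma_\beta a_\alpha a_{\bar\gamma}\ \text{ at }\beta,\qquad-i\sigma_\gamma a_\alpha a_{\bar\beta}\ \text{ at }\gamma .
$$

Put $\hat N_\alpha(t,s)=\langle a_\alpha(t)a_{\bar\alpha}(s)\rangle$ and $\hat G_\alpha=\langle\Phi_{\alpha\alpha}\rangle$. They satisfy the exact equations

$$
\begin{aligned}
(\partial_t+i\omega_\alpha)\hat N_\alpha(t,s)&=-\frac i2\sigma_\alpha\sum_{\beta,\gamma}\langle J_{\bar\alpha\beta\gamma}a_\beta(t)a_\gamma(t)a_{\bar\alpha}(s)\rangle,\\
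(\partial_t+i\omega_\alpha)\hat G_\alpha(t,s)&=-i\sigma_\alpha\sum_{\beta,\gamma}\langle J_{\bar\alpha\beta\gamma}a_\gamma(t)\Phi_{\beta\alpha}(t,s)\rangle .
\end{aligned}
$$

Apply (13) and (12). By (11), the terms containing an off-diagonal entry of $\Phi$ contribute $\prec M^{-1/2}$ in $\|\cdot\|_L$. So does the term $b(\partial a,\cdot)$, whose operator norm is $\prec M^{-1/2}$ by (8). The remaining terms in the first equation are

$$
\begin{aligned}
&\frac12\sum_{\beta,\gamma}|J_{\bar\alpha\beta\gamma}|^2\int_0^s\big\langle\Phi_{\bar\alpha\bar\alpha}(s,u)\,[a_\beta(t)a_{\bar\beta}(u)]\,[a_\gamma(t)a_{\bar\gamma}(u)]\big\rangle\,du\\
&\quad-\sigma_\alpha\sum_{\beta,\gamma}\sigma_\beta|J_{\bar\alpha\beta\gamma}|^2\int_0^t\big\langle[a_\alpha(u)a_{\bar\alpha}(s)]\,\Phi_{\beta\beta}(t,u)\,[a_\gamma(t)a_{\bar\gamma}(u)]\big\rangle\,du .
\end{aligned}
$$

In the second equation, only the $(\beta,\alpha)$ entry of $2(\partial b)(a,\cdot)$, which is $-i\sigma_\beta a_{\bar\gamma}$, remains. It gives

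$$
-\sigma_\alpha\sum_{\beta,\gamma}\sigma_\beta|J_{\bar\alpha\beta\gamma}|^2\int_s^t\big\langle\Phi_{\alpha\alpha}(u,s)\,\Phi_{\beta\beta}(t,u)\,[a_\gamma(t)a_{\bar\gamma}(u)]\big\rangle\,du .
$$

Lemma 2 factorizes all three averages. The initial conditions and the symmetry $\hat N_\alpha(s,t)=\hat N_{\bar\alpha}(t,s)$ hold exactly. Hence the corresponding $(\hat g,\hat c)$ satisfy (5) with $K^L$ in place of $K$, up to an error $\prec M^{-1/2}$ in $\|\cdot\|_L$.

### 3.5. Comparison with the DIA solution

For $e\in\mathbb T$, let $y(t)$ be the largest change of $g$ or $c$, up to time $t$, under the shift $p\mapsto p+e$. Since the data are Lipschitz, (5) gives

$$
y(t)\le C|e|\big(1+\lambda^2T^2(1+T)\big)+C\lambda^2\int_0^tt'y(t')\,dt'.
$$

By (6), $\exp(C\lambda^2T^2)\prec1$. Gronwall's inequality shows that $g$ and $c$ have Lipschitz constants $\prec1$.

Replacing $K$ by a Riemann sum therefore costs $\prec L^{-1}$. The primed sum omits $O(1)$ terms for each $p\ne0$, and all terms for $p=0$. This costs $\prec M^{-1/2}$ in $\|\cdot\|_L$. So $(g,c)$ also satisfies the lattice equations, up to an error $\prec\eta$.

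Cauchy–Schwarz gives $\|K_v^L(f,h)w\|_L\le C\|f\|_L\|h\|_L\|w\|_L$. Let $\delta(t)$ be the supremum of $\|\hat g-g\|_L+\|\hat c-c\|_L$ up to time $t$. While $\delta\le1$,

$$
\delta(t)\le M^{o(1)}\eta+C\lambda^2\int_0^tt'\delta(t')\,dt'.
$$

Thus $\delta\prec\eta$ on $[0,t_*]$, which is (a).

The sums in (b) have Lipschitz constants $\prec M^{-1/2}$ on $\mathcal G$. Part (b) follows from (a), (7) and a union bound over a polynomially fine time grid. Its exceptional subset of $\mathcal A(t_*)$ has probability less than $M^{-D-1}$.

It remains to establish (9). Taking $\varphi=1$ and $s=t$ in (b) gives $\|a(t)\|^2\le(2R+o(1))M\le\rho^2$ on $[0,t_*]$, outside that exceptional subset. By (8), the norm needs a time at least $t_1=(C\lambda\sqrt{\log M})^{-1}$ to grow from $\rho$ to $2\rho$. Consequently, (9) at $t_*$ implies

$$
\mathbb P\big(\mathcal A(t_*)\setminus\mathcal A(\min(t_*+t_1,T))\big)\le M^{-D-1}.
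$$

Lemma 1 starts the induction at $t_*=0$. By (6), at most $\log M$ steps are needed, so the accumulated failure probability stays below $M^{-D}$. All estimates are uniform in $t_*$. This proves Theorem 1. ∎

## 4. Properties of the Correlation of the Complex Amplitude

**Realizability.** For each $\alpha$, the kernel $N_\alpha(t,s)$ is positive semidefinite throughout the lifespan of the solution. Indeed, $\sum z_iz_j^*\hat N_\alpha(t_i,t_j)\ge0$ for any times $t_i$ and numbers $z_i$. Theorem 1(a) and continuity in $p$ transfer this inequality to $N$. In particular, the wave action is never negative.

**Global validity at strong coupling.** Suppose that a continuous function $\mu>0$ on $\mathbb T$ satisfies $\mu(q+r)=\mu(q)+\mu(r)$ whenever $\mathcal T^{q+r}_{qr}\ne0$. A momentum component provides one if the interacting wavenumbers lie in a compact subset of an open half-space. Then the DIA solution is global for every $\lambda$, and Theorem 1 applies to every fixed $T$.

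To see this, note that (2) conserves $\sum\mu|a|^2$. By Theorem 1(b), $\int\mu N(t,t)\,dp$ is conserved as well. Realizability then gives $\|N(t,s)\|_{L^1}\le C$, and so $\|S\|_\infty\le C\|G\|_\infty$ and $\|F\|_\infty\le C\|N\|_\infty$.

For $\nu>2$, the weight $w(x)=e^{\nu x}(1+x)^{-2}$ satisfies

$$
w\ge1,\qquad\int_0^xw(x-y)w(y)\,dy\le8w(x),\qquad\int_0^xw\le\frac{w(x)}{\nu-2}.
$$

For large $\nu$, the first equation of (5) therefore improves the bound $\|G(t,s)\|_\infty\le2w(t-s)$ to $\frac32w(t-s)$. By continuity the bound always holds. The second equation of (5) now gives a linear Gronwall inequality for $\|N\|_\infty$, which excludes blow-up.

**Fluctuation–dissipation relation.** The reduced closure of [1] uses the further relation $N(t,s)=N(s,s)G(t,s)$. It cannot be exact for an evolving spectrum. By (5), $\partial_tg(t,s)$ vanishes at $s=t$, whereas $\frac d{dt}c(t,t)=2\,\mathrm{Re}\,\partial_tc(t,s)|_{s=t}$. The relation would therefore force $N(t,t)$ to be constant. The next section shows that it holds asymptotically at weak coupling.

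## 5. Recovery of the Kinetic Equation

In this section, $\omega$ and $|\mathcal T|^2$ are smooth, $d\ge2$, and the following condition is imposed.

**(ND)** On the support of $\mathcal T^{q+r}_{qr}$, the group velocities at $q$, $r$ and $q+r$ are pairwise distinct, and the Hessian of $\omega$ has rank at least two at each of these wavenumbers.

An example is the capillary law $\omega=|p|^{3/2}$, cut off smoothly to an annulus, with the couplings near $q=r$ removed. Those couplings are non-resonant, so their removal does not change (3).

Write $[v]=1+|v|$, and let $H^m$ be the Sobolev space in $p$. Constants may now also depend on $m$ and on the kinetic solution.

**Lemma 3.** *For integers $m\ge2d+2$ and $-2\le j\le1$,*

$$
\|K_v(f,h)\|_{H^{m+j}}\le C[v]^{j-1}\|f\|_{H^m}\|h\|_{H^m}.\tag{14}
$$

*Moreover, for any interval $I\subset[0,t]$,*

$$
\Big\|\int_IK_v(f_v,h_v)\,w_v\,dv\Big\|_{H^m}\le C\sqrt{\log(2+t)}\;\sup_v\big(\|f_v\|_{H^m}\|h_v\|_{H^m}\|w_v\|_{H^m}\big).\tag{15}
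$$

*Proof.* Fix the signs, and put $\mathcal I[\phi](k)=\int\phi(k_\beta,k-k_\beta)\,dk_\beta$. For a smooth amplitude $\psi$ supported in $\operatorname{supp}W$, we first show

$$
\|\mathcal I[\psi e^{i\Omega v}f_\beta h_\gamma]\|_{L^2}\le C[v]^{-1}\|f\|_{L^2}\|h\|_{H^d}.\tag{16}
$$

Insert a cutoff $\chi(k_\gamma)$ that equals one on the support of $\psi$ and is supported where the Hessian has rank at least two. Expand $\psi$ and $h$ in absolutely convergent Fourier series. Up to unimodular factors, each term is a convolution of $f$ with a modulation of $\chi e^{-i\omega_\gamma v}$. Its $L^2$ operator norm is the largest Fourier coefficient of that function. This is $O([v]^{-1})$ by stationary phase in two variables [16]. Thus (16) holds, and so does its version with $f$ and $h$ interchanged.

Let $\nabla_\beta,\nabla_\gamma$ be the gradients in $k_\beta,k_\gamma$, and let $\mathcal D=\nabla_\beta-\nabla_\gamma$. Then $\nabla\mathcal I[\phi]=\mathcal I[\nabla_\beta\phi]=\mathcal I[\nabla_\gamma\phi]$. By (ND), $\mathcal D\Omega\ne0$ on $\operatorname{supp}W$, and

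$$
\mathcal I[e^{i\Omega v}\phi]=\frac iv\,\mathcal I\Big[e^{i\Omega v}\,\mathcal D\cdot\Big(\phi\,\frac{\mathcal D\Omega}{|\mathcal D\Omega|^2}\Big)\Big].
$$

For $v\ge1$, use this identity whenever a derivative falls on the phase. Each derivative of $K_v$ then costs at most one derivative of $f$ or $h$, and no power of $v$. Each further use of the identity gains $v^{-1}$ at the cost of one derivative.

For $j\le0$, this produces terms of size $v^j$ with at most $m$ derivatives shared between $f$ and $h$. One factor carries at most $m/2$ of them, so (16) applies. For $j=1$, take the last derivative with whichever of $\nabla_\beta,\nabla_\gamma$ acts on the less differentiated factor. The phase costs one factor $v$, and (16) still applies since $m/2+1+d\le m$. For $v\le1$, the same argument works without integration by parts. This proves (14).

For (15), apply a derivative $\partial^\kappa$ with $|\kappa|\le m$ to the product. By (14) and Sobolev embedding, terms with fewer than $m$ derivatives on $K_v$ are $O([v]^{-2})$ in $L^2$, and hence integrable. The remaining term $y_v=(\partial^\kappa K_v)w_v$ satisfies $\|y_v\|_{H^1}\le C$ and $\|y_v\|_{H^{-1}}\le C[v]^{-2}$, with the supremum in (15) normalized to one. Therefore

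$$
\Big\|\int_Iy_v\,dv\Big\|_{L^2}^2\le2\iint_{0<v<v'<t}\|y_v\|_{H^1}\|y_{v'}\|_{H^{-1}}\,dv\,dv'\le C\log(2+t).\qquad∎
$$

By (14), $K_\infty=\int_0^\infty K_v\,dv$ maps smooth functions to smooth functions. Since $\mathrm{Re}\int_0^\infty e^{i\Omega v}dv=\pi\delta(\Omega)$, equation (3) is equivalent to

$$
\partial_\tau n=2\,\mathrm{Re}\big[\tfrac12K_\infty(n,n)-\Gamma n\big],\qquad\Gamma=\sigma K_\infty(\sigma,n).\tag{17}
$$

Under (ND) the resonant surfaces are smooth, so the collision integral is a bounded quadratic map on every $C^k$. Smooth data therefore have smooth local solutions. For such a solution and $t\ge s$, define

$$
g^0(t,s)=\exp\Big(-\int_{\lambda^2s}^{\lambda^2t}\Gamma(\tau)\,d\tau\Big),\qquad c^0(t,s)=n(\lambda^2s)\,g^0(t,s),
$$

and extend $c^0$ by $c^0_\alpha(s,t)=c^0_{\bar\alpha}(t,s)$.

**Theorem 2.** *Assume (ND). Let $n$ be a smooth solution of (3) on any finite interval $[0,\tau_*]$, with $n(0)=n_0$, and let $m\ge2d+2$. For small $\lambda$, the DIA solution exists on $[0,\tau_*/\lambda^2]$ and satisfies there*

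$$
\|g-g^0\|_{H^m}+\|c-c^0\|_{H^m}\le C\lambda^2e^{C\sqrt{\log(1/\lambda)}}.\tag{18}
$$

*Proof.* In $H^{m+2}$, the functions $g^0$ and $c^0$ are bounded and $C\lambda^2$-Lipschitz in each time. Let $A^0,B^0$ be $A,B$ evaluated on $(g^0,c^0)$, and put $v=t-u$.

Replacing $u$ by $t$ in the slowly varying factors changes each of them by $O(\lambda^2v)$. By (14), applied with $m+2$ and $j=-2$, the kernel is $O([v]^{-3})$ in $H^m$. Hence, in $H^m$, with $n$ and $\Gamma$ evaluated at $\lambda^2t$,

$$
\begin{aligned}
A^0(t,s)&=-\Gamma g^0(t,s)+O(\lambda^2+[t-s]^{-2}),\\
B^0(t,s)&=-\Gamma c^0(t,s)+O(\lambda^2+[t-s]^{-2}),\\
B^0(t,t)&=\tfrac12K_\infty(n,n)-\Gamma n+O(\lambda^2+[t]^{-2}).
\end{aligned}
$$

In the second line, the first integral of $B$ belongs to the error because it involves only $v\ge t-s$. Integrating in time and using (17) shows that $(g^0,c^0)$ satisfies (5) up to $O(\lambda^2)$.

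By (14), system (5) is locally well posed in $H^m$ and continues while its norm is bounded. Let $\delta(t)$ be the supremum of the left side of (18) up to time $t$. While $\delta\le1$, (15) gives

$$
\delta(t)\le C\lambda^2+C\lambda^2\sqrt{\log(1/\lambda)}\int_0^t\delta(t')\,dt'.
$$

Gronwall's inequality gives (18) for $\lambda^2t\le\tau_*$. The right side of (18) tends to zero, which closes the continuity argument. ∎

Theorem 2 also identifies the damping rate $\lambda^2\,\mathrm{Re}\,\Gamma$ and the frequency shift $\lambda^2\,\mathrm{Im}\,\Gamma$. It justifies the fluctuation–dissipation relation up to the error in (18).

**Theorem 3.** *Under the hypotheses of Theorem 2, let $\lambda\to0$ and $L\to\infty$ with $\lambda^2\log L\to\infty$. For every Lipschitz function $\varphi$ and every $D$, with probability $1-O(M^{-D})$, the solution of (2) exists up to time $\tau_*/\lambda^2$ and*

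$$
\sup_{\tau\le\tau_*}\Big|\frac1M\sum_{p\in\Lambda}\varphi(p)\,|a(p,\tau/\lambda^2)|^2-\int_{\mathbb T}\varphi(p)\,n(p,\tau)\,dp\Big|\le C\lambda^2e^{C\sqrt{\log(1/\lambda)}}.
$$

*Proof.* Take $T=\tau_*/\lambda^2$. Condition (6) follows from $\lambda^2\log L\to\infty$. Theorem 2 supplies a bound $R$ independent of $\lambda$. Apply Theorem 1(b), then (18) at $s=t$, and replace the Riemann sum by an integral. The additional error $M^{o(1)}\eta$ is smaller than every power of $\lambda$. ∎

## 6. Concluding Remark

### 6.1. Discussion

Each of the three assumptions of [1] is replaced above by an estimate.

- The smallness of the direct-interaction field is proved in §3.4.
- The vanishing of the triple correlation without the direct interaction is replaced by the average (13) over the phase of that triad.
- The independence of the response and the amplitudes is replaced by Lemma 2.

The random phases are essential to (8) and (13). No claim is made that DIA is exact for prescribed coefficients such as $\varepsilon\equiv1$. The wavenumber domain is bounded, and the convergence in Theorem 1(a) is in mean square over the modes. Theorems 2 and 3 require (ND) on all coupled triads, including the non-resonant ones. Theorem 3 also requires an exponentially large box. Theorem 1 needs no condition on the resonances, and so it covers degenerate systems in which the time scales do not separate.

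### 6.2. Conclusion

For a single three-wave field with random triad phases, the DIA equations are the exact large-box dynamics at any nonlinearity, on their whole lifespan. Their solutions are realizable, and they are global when a positive additive invariant exists. At weak coupling and for non-degenerate triads, both the DIA equations and the Hamiltonian flow converge to the kinetic equation, at the rate $\lambda^{2-o(1)}$, for as long as its solution is smooth.

## References

1. N. Yokoyama, *Wave turbulent statistics in non-weak wave turbulence*, arXiv:1105.1502.
2. A. C. Newell, S. Nazarenko, L. Biven, Physica D 152–153 (2001) 520.
3. R. H. Kraichnan, J. Fluid Mech. 5 (1959) 497.
4. S. Goto, S. Kida, Physica D 117 (1998) 191.
5. R. H. Kraichnan, *A theory of turbulence dynamics*, Second Symposium on Naval Hydrodynamics (1958); J. Math. Phys. 2 (1961) 124.
6. X.-Y. Hu, V. Rosenhaus, Phys. Rev. E 108 (2023) 054132.
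7. V. Rosenhaus, D. Schubring, *Kinetic equations and turbulence in large N vector and SYK-like models*, arXiv:2610.19130.
8. G. Ben Arous, A. Dembo, A. Guionnet, Probab. Theory Relat. Fields 136 (2006) 619.
9. Y. Deng, Z. Hani, *Long time justification of wave turbulence theory*, arXiv:2311.10082.
10. G. Dubach, P. Germain, B. Harrop-Griffiths, *On the derivation of the homogeneous kinetic wave equation for a nonlinear random matrix model*, Ars Inveniendi Analytica (2023).
11. G. Staffilani, M.-B. Tran, *On the wave turbulence theory for a stochastic KdV type equation*, arXiv:2106.09819.
12. E. Brun, *Long time well-posedness and wave turbulence limit for a quadratic non-linear Schrödinger equation with well prepared random initial data*, arXiv:2609.28093.
13. M. Ledoux, *The Concentration of Measure Phenomenon*, AMS, 2001, Ch. 5.
14. M. T. Boedihardjo, *Injective norm of random tensors with independent entries*, arXiv:2412.21193.
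15. G. Dai, K. Wang, *Sharp injective norm bounds for inhomogeneous Gaussian tensors and sparse extensions*, arXiv:2611.02813.
16. E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993, Ch. VIII.
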